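\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Hv}{H_{\rm van}}
\newcommand{\Ha}{H_{\rm amb}}
\newcommand{\Mb}{\overline{M}}

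\begin{document}
\title[The full quantum $D$-module]{Equivariant Floer Cohomology and the Full Quantum $D$-module of Toric Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Iritani, equivariant Floer cohomology reconstructs the ambient part of the big quantum $D$-module of a toric complete intersection. We extend the reconstruction to the whole cohomology, for every smooth complete intersection of ample divisors in every smooth projective toric variety. Any number of vanishing classes may be inserted, and no assumption is made on the canonical class, the degrees or the monodromy. The proof combines two localization relations of Fan and Lee with a classification of the complete intersections to which they do not apply. We also treat a class of hypersurfaces which are only nef.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

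Let $X$ be a smooth projective toric variety and let $\mV=\mV_1\oplus\dots\oplus\mV_l$ be a sum of line bundles on it. Following a proposal of Givental, Iritani \cite{Ir1,Ir2} attached to this pair an equivariant Floer cohomology $FH^*_{T^2}(L_{X/\mV})$. It is a $D$-module generated by an explicit hypergeometric series. The main theorem of \cite{Ir2} says that a generalized mirror transformation turns it into the big quantum $D$-module (QDM for short) of $X$ twisted by $\mV$. This was proved under a condition on $X$, which the mirror theorems of \cite{Br,CCIT} have since removed.

For convex $\mV$, the twisted theory describes the zero locus $N\subset X$ of a section, but it sees only the \emph{ambient} classes, those restricted from $X$. They are often a small part of the cohomology. For a quartic threefold they span $4$ dimensions out of $64$. We ask whether Floer cohomology reconstructs the big QDM of $N$ over all of $H^*(N)$.

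Much is known when $X$ is a projective space. Hu \cite{Hu} studied the problem using monodromy and the WDVV equation. He solved it for cubics, for odd-dimensional intersections of two quadrics and in some further cases, and proposed a conjectural recursion in general. Arg\"uz, Bousseau, Pandharipande and Zvonkine \cite{ABPZ} found an algorithm in all genera, based on factoring the equations of $N$. They mention toric ambient spaces as a natural next case. For more general $X$, the methods of Gathmann \cite{Ga} and of Fan and Lee \cite{FL1,FL2} allow non-ambient insertions as long as their number is bounded in terms of the degree of the curve.

We show that the answer is yes for \emph{every} smooth projective toric variety and \emph{every} sum of ample line bundles (Theorem \ref{thm:main}). The reconstruction takes one of two forms.

In the first, all invariants of $N$ are obtained by a linear recursion from the Floer cohomologies of $X$ and of its toric divisors, twisted by summands of $\mV$. The only other input is the Poincar\'e pairing. The relations used are those of Fan and Lee; our observation is that two of them complement each other. One computes the invariants with few non-ambient insertions. The other computes all invariants in degrees that meet some toric divisor negatively. In the remaining \emph{movable} degrees, invariants with many non-ambient insertions vanish for reasons of dimension, provided that a numerical condition holds (Condition \ref{cond}). A similar dimension count appears for ambient invariants of higher genus in \cite{CJR}.

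The second form applies when the condition fails, and most of our work lies here. We classify all such complete intersections (Theorem \ref{thm:class}). They are obtained from toric varieties, curves, surfaces and cubic threefolds by projective bundles, blow-ups and blow-downs. Known formulas for these operations, together with Hu's result on cubic threefolds, then complete the reconstruction. The classification also shows that the first form applies whenever $h^{p,q}(N)\neq0$ for some $|p-q|\ge2$.

The strongest statement one could hope for would allow every convex $\mV$. We do not prove this. We prove it for hypersurfaces under a condition on the faces of the Newton polytope (Theorem \ref{thm:nef}). Our reconstruction is recursive, and we do not claim a closed formula.

Section 2 reviews the results that we use. Section 3 derives the two relations. Section 4 contains the classification and does not use Gromov--Witten theory. Section 5 proves the reconstruction theorems, and Section 6 gives examples.

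\section{Big QDMs and Equivariant Floer Cohomology}

\subsection{Big QDM}
Cohomology has complex coefficients and includes the odd degrees. Curve classes are taken modulo torsion. By the \emph{invariants} of a smooth projective variety $M$ we mean the numbers
\[
\langle\alpha_1\psi^{k_1},\dots,\alpha_s\psi^{k_s}\rangle^M_d
=\int_{[\Mb_{0,s}(M,d)]^{\rm virt}}\prod_{i=1}^s e_i^*(\alpha_i)\psi_i^{k_i},
\qquad \alpha_i\in H^*(M).
\]
Let $\{p_i\}$ be a homogeneous basis of $H^*(M)$ and let $t^i$ be the dual supercommuting co-ordinates. The \emph{big QDM} of $M$ is $H^*(M)[\hbar][\![Q,t]\!]$ with the Dubrovin connection $\hbar\,\partial/\partial t^i+p_i*$. It carries its standard frame and the Poincar\'e pairing. By the topological recursion relations, knowing it is equivalent to knowing the invariants of $M$.

Let $\nu$ be a sum of line bundles on $M$, on each of which $\C^*$ acts with a non-zero weight. The \emph{$\nu$-local invariants} are defined by dividing the integrand above by the equivariant Euler class $e(R\pi_*f^*\nu)$. Here $\pi$ and $f$ are the universal curve and the universal map. We use the quantum Riemann--Roch theorem in the following form.

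\begin{theorem}[\cite{CG}]\label{thm:qrr}
The $\nu$-local invariants of degree $d$ are given by a universal formula in the invariants of $M$ of degrees $d'$ with $d-d'$ effective. The formula involves only the Poincar\'e pairing, the cup product and the Chern classes of the summands of $\nu$. The same holds for a theory which is already twisted.
\end{theorem}

\subsection{The ambient part}
Let $D_i$, $i\in I$, be the toric prime divisors of $X$. Put $u_i=[D_i]$ and $v_a=c_1(\mV_a)$. The module $FH^*_{T^2}(L_{X/\mV})$ is identified in \cite{Ir2} with the $D$-module generated by
\[
I_{X,\mV}=\sum_dQ^d\prod_{i\in I}
\frac{\prod_{j\le0}(u_i+j\hbar)}{\prod_{j\le u_i\cdot d}(u_i+j\hbar)}
\prod_{a=1}^l
\frac{\prod_{j\le v_a\cdot d}(v_a+\lambda+j\hbar)}{\prod_{j\le0}(v_a+\lambda+j\hbar)}.
\]
Its generalized mirror transformation is the big QDM of $X$ twisted by the equivariant Euler class of $\mV$. For arbitrary $X$, this follows from the case $\mV=0$, proved in \cite{Br,CCIT}, and from \cite[\S5.3.2]{Ir2}. For convex $\mV$, the twisted virtual class at $\lambda=0$ is the push-forward of the virtual class of the zero locus \cite{KKP}. With Theorem \ref{thm:qrr} this gives the following.

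\begin{theorem}\label{thm:amb}
Let $\mV$ be a sum of nef line bundles and let $N$ be the zero locus of a transverse section. Consider the invariants of $N$, or its $\nu$-local invariants, where $\nu$ and all insertions are restricted from $X$. Their sums over the degrees with a given image in $H_2(X)$ are computed from $FH^*_{T^2}(L_{X/\mV})$.
\end{theorem}

\subsection{Projective bundles, blow-ups and cubic threefolds}
By \emph{classical data} we mean cohomology rings with their pairings, lattices of curve classes, restriction maps and Chern classes.

\begin{theorem}\label{thm:blow}
Let $Z\subset M$ be smooth projective varieties and let $\mE$ be a vector bundle on $M$. There are explicit recursions which, given the classical data, compute
\begin{enumerate}
\item the invariants of $\PP(\mE)$ from those of $M$;
\item the invariants of $\Bl_ZM$ from those of $M$ and $Z$;
\item the invariants of $M$ from those of $\Bl_ZM$ and $Z$.
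\end{enumerate}
\end{theorem}

Parts (1) and (2) are proved in \cite{Fan}, and in terms of QDMs in \cite{IK,Ir3}. For (3), degenerate $M$ to the normal cone of $Z$. All classes of $M$ extend over this degeneration, so the degeneration formula \cite{Li} applies. The relative invariants of a smooth pair are computed from the absolute invariants of the variety and of the divisor \cite[Theorem 2]{MP}. Apart from $\Bl_ZM$, the varieties that occur are projective bundles over $Z$.

\begin{theorem}[\cite{Hu}]\label{thm:hu}
The genus zero potential of a smooth cubic threefold has the form $\sum_jF^{(j)}(t)s^j/j!$. Here $t$ is the ambient parameter and $s$ is a quadratic function of the parameter in $H^3$, given by the Poincar\'e pairing. The potential is computed from $F^{(0)}$ by the WDVV equation, homogeneity and the two values $F^{(2)}(0)=1$, $F^{(4)}(0)=0$ at $Q=1$.
\end{theorem}

\section{Reconstruction Along a Divisor}

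The relations in this section are due to Fan and Lee \cite{FL1,FL2}. We derive them in the form that we need.

\subsection{Localization}
Let $\iota\colon Z\hookrightarrow M$ be a smooth divisor in a smooth projective variety, and put $\rho=[Z]$. Let $W$ be the blow-up of $M\times\PP^1$ along $Z\times0$. Its exceptional divisor $E$ is a $\PP^1$-bundle over $Z$. Let $\C^*$ act on $\PP^1$ with tangent weight $\lambda$ at $0$. The fixed locus of $W$ consists of
\begin{itemize}
\item $M_\infty=M\times\infty$, with normal Chern root $-\lambda$;
\item the proper transform $M_0$ of $M\times0$, with normal Chern root $\lambda-\rho$;
\item a section $Z_0\subset E$, with normal Chern roots $\rho-\lambda$ and $\lambda$.
\end{itemize}
We consider curves of degree zero over $\PP^1$. The irreducible invariant curves of this kind which are not fixed are the fibres of $E\to Z$. They join $M_0$ to $Z_0$. The intersection number of $E$ with a curve is
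\begin{equation}\label{eq:Edeg}
\rho\cdot d\ \text{ for class $d$ in $M_0$},\qquad
0\ \text{ in $Z_0$ or $M_\infty$},\qquad
-1\ \text{ for a fibre}.
\end{equation}

Virtual localization \cite{GP} writes an invariant of $W$ as a sum of terms $\Cont_\Gamma$ over decorated trees $\Gamma$. A vertex represents a stable map to a fixed component, with normal bundle $\nu$. It contributes $1/e(R\pi_*f^*\nu)$. An edge represents an $m$-fold cover of a fibre, and these are parametrized by $Z$. With $x=(\lambda-\rho)/m$, it contributes
\[
\frac{\prod_{j=1}^{m-1}(\rho+jx)}{(-1)^m\,m\,(m!)^2x^{2m}}.
\]
Its ends at $M_0$ and $Z_0$ contribute $e(\nu)/(x-\psi)$ and $e(\nu)/(-x-\psi)$. One integrates over the fibre product of these spaces and divides by $|\operatorname{Aut}\Gamma|$, with the usual conventions at unstable vertices. After splitting the diagonals, $\Cont_\Gamma$ is an explicit expression in local invariants of $M$ and $Z$.

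\subsection{Two relations}
We compare degrees using a fixed ample class on $M$. The insertions below are homogeneous, and their total degree, including $\psi$-classes, is the virtual dimension.

\begin{proposition}\label{prop:rel}
Let $0\ne d\in H_2(M)$.

{\rm(i)} Let $\alpha_1,\dots,\alpha_k\in H^*(Z)$, and let the remaining insertions be restricted from $M$. If $k\le\rho\cdot d+1$, then
\[
\sum_{\iota_*d'=d}\langle\alpha_1\psi^{k_1},\dots,\alpha_s\psi^{k_s}\rangle^Z_{d'}
=(-1)^{\rho\cdot d}\lambda^{\rho\cdot d+2-k}\sum\nolimits'\Cont_\Gamma,
\]
where the sum is over trees whose vertices on $Z_0$ all have degree smaller than that of $d$.

{\rm(ii)} Let $\alpha_1,\dots,\alpha_s\in H^*(M)$. If $\rho\cdot d<0$, then
\[
\langle\alpha_1\psi^{k_1},\dots,\alpha_s\psi^{k_s}\rangle^M_d
=-\lambda^{1-\rho\cdot d}\sum\nolimits'\Cont_\Gamma,
\]
where the sum is over trees with no vertex on $M_\infty$, whose vertices on $M_0$ all have degree smaller than that of $d$.

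The curve class and the insertions on $W$ are specified in the proof.
\end{proposition}

\begin{proof}
(i) Take the class on $W$ which projects to $d$ and has degree zero on $E$. Lift $\alpha_1,\dots,\alpha_k$ by pulling back to $E$ and pushing forward to $W$. These lifts restrict to $\lambda\alpha_i$ on $Z_0$. Lift the other insertions from $M$. The resulting invariant of $W$ is a polynomial in $\lambda$, since $W$ is projective. It is homogeneous of degree $k-2-\rho\cdot d<0$, so it vanishes.

Suppose that a tree has a vertex on $Z_0$ carrying the full degree. Then all other vertices have degree zero, and \eqref{eq:Edeg} shows that there is no edge. For such a tree, $e(R\pi_*f^*\nu)$ is $\lambda(-\lambda)^{\rho\cdot d+1}$ plus classes of positive degree on the moduli space. The latter do not contribute, by dimension. These trees therefore give the left-hand side multiplied by $(-1)^{\rho\cdot d+1}\lambda^{k-2-\rho\cdot d}$.

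(ii) Take the class $d$ in $M_0$, and pull back all insertions from $M$. The invariant of $W$ has degree $\rho\cdot d-1<0$, so it vanishes. The class has non-zero degree on $E$, so $M_\infty$ does not contribute. As before, a tree with a vertex of full degree on $M_0$ has no edge. It gives $\lambda^{\rho\cdot d-1}$ times the left-hand side.
\end{proof}

\begin{lemma}\label{lem:dim}
Let $\dim M=n$ and $d\neq0$. Suppose that $c_1(M)\cdot d\le(k-2)(n/2-1)$. Then every invariant of degree $d$ having $k$ of its insertions in $H^n(M)$ vanishes.
\end{lemma}

\begin{proof}
Cap $[\Mb_{0,k}(M,d)]^{\rm virt}$ with these $k$ classes. The result has real dimension $2(n-3+c_1(M)\cdot d+k)-kn\le-2$, so it is zero. The virtual class with more markings is pulled back along the forgetful map. The projection formula gives the claim.
\end{proof}

\begin{definition}\label{def:rec}
A smooth projective variety is \emph{reconstructible} if its big QDM, over the whole cohomology, is computed from equivariant Floer cohomologies of toric pairs and from classical data. The permitted steps are the recursions of Section 2, Proposition \ref{prop:rel}, Lemma \ref{lem:dim} and deformation invariance.
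\end{definition}

\begin{lemma}\label{lem:low}
Toric varieties, cubic threefolds and varieties of dimension at most two, all smooth and projective, are reconstructible.
\end{lemma}

\begin{proof}
The first two cases are Theorems \ref{thm:amb} and \ref{thm:hu}. A curve other than $\PP^1$ contains no rational curve. A surface is an iterated blow-up of $\PP^2$, of a $\PP^1$-bundle over a curve, or of a surface with nef canonical class. In the last case the invariants of non-zero degree vanish, by Lemma \ref{lem:dim} with $k=0$. Now apply Theorem \ref{thm:blow}.
\end{proof}

\section{Classification of the Exceptional Cases}\label{sec:class}

In this section $\mV_1,\dots,\mV_l$ are ample and $l\ge1$. We take $N$ to be the zero locus of a general section, and write $n=\dim N$ and $m=n+l=\dim X$. We regard $c_1(N)=\sum_iu_i-\sum_av_a$ as a class on $X$.

\subsection{Statement}
Call $\xi\in H_2(X,\R)$ \emph{movable} if $u_i\cdot\xi\ge0$ for all $i$. Put $\supp\xi=\{i:u_i\cdot\xi\neq0\}$. Let $\Xi$ be the polytope of movable classes with $v_a\cdot\xi\le1$ for all $a$, and put
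\[
\mu(N)=\max_{\xi\in\Xi}\,c_1(N)\cdot\xi .
\]

\begin{condition}\label{cond}
$\mu(N)\le n/2-1$.
\end{condition}

For $l=1$, the number $\mu(N)+1$ is the $\mathbb{Q}$-codegree of the Newton polytope \cite{DHNP}. As in that paper, we bound it using widths of the polytope. A related classification, for $\mathbb{Q}$-normal polytopes of large codegree, is given in \cite{AM}.

Projective bundles parametrize lines. A \emph{quadric fibration} is a smooth divisor of fibre degree two in a projective bundle over $\PP^1$.

Let $\varphi\colon\mE\to\mG$ be a map of vector bundles on a smooth projective toric variety $X'$, with $c=\rank\mE-\rank\mG\ge1$. Suppose that $\varphi$ has corank at most one everywhere. Suppose also that its degeneracy scheme $N'$ is smooth of codimension $c+1$, or empty. The variety of lines in the kernels of $\varphi$ is then called a \emph{scroll with centre $N'$}.

\begin{theorem}\label{thm:class}
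Suppose that $n\ge3$ and that Condition \ref{cond} fails. Then $N$ is one of the following:
\begin{itemize}
\item[(a)] a threefold birational to a cubic hypersurface in $\PP^4$, possibly singular;
\item[(b)] a quadric, a smooth intersection of two quadrics, or the blow-up of the latter along a linear subspace;
\item[(c)] a quadric fibration, possibly blown up along a linear subspace in each of one or two smooth fibres;
\item[(d)] a scroll whose centre has dimension at most one, is a surface with $p_g=0$, or is of type {\rm(a)}, {\rm(b)} or {\rm(c)}.
\end{itemize}
\end{theorem}

\subsection{Classes of degree one and two}
Let $b_i$ be the primitive generators of the rays of the fan. A class $\xi$ is the same thing as a relation $\sum(u_i\cdot\xi)b_i=0$. An ample class $A$ has a smooth lattice polytope $P_A=\{\ell_i\ge0\}$, where $\ell_i$ is an integral affine function with linear part $b_i$. The faces of $P_A$ correspond to the cones of the fan. We have the identity of functions
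\begin{equation}\label{eq:ell}
\sum_i(u_i\cdot\xi)\,\ell_i=A\cdot\xi .
\end{equation}

\begin{lemma}\label{lem:one}
Let $\beta$ be a movable integral class with $A\cdot\beta=1$ for some ample $A$. Then $X$ is a toric $\PP^p$-bundle, $\beta$ is the class of a line in a fibre, and $|\supp\beta|=p+1$.
\end{lemma}

\begin{proof}
Put $C=\supp\beta$. Each $\ell_i$ is at least $1$ at some vertex. So the coefficients in \eqref{eq:ell} equal $1$ on $C$, and every vertex lies on all facets in $C$ but one. Suppose that a vertex misses the facet $i\in C$. The edge from it which leaves the facet $j\in C$ ends on the facet $i$. Thus in any maximal cone the omitted element of $C$ can be changed at will. This describes the fan of a projective bundle.
\end{proof}

A \emph{ruling} is a movable integral class $\beta$ with $v_a\cdot\beta=1$ for all $a$. Its \emph{size} is $|\supp\beta|$. If $i\in\supp\beta$, then $\supp\beta\setminus\{i\}$ is the smallest cone containing $-b_i$. Distinct rulings therefore have disjoint supports.

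\begin{lemma}\label{lem:two}
Suppose that there is no ruling. Let $\beta\ne0$ be a movable integral class with $v_a\cdot\beta\le2$ for all $a$, and put $C=\supp\beta$. Then $\beta$ is the relation $\sum_Cb_i=0$, and every proper subset of $C$ spans a cone. If $|C|=m+1$, then $X=\PP^m$. If $|C|=m$ and $l=1$, then $N$ is of type {\rm(c)}.
\end{lemma}

\begin{proof}
The set $C$ does not span a cone, so it contains a primitive collection $C'$. The primitive relation $R$ of $C'$ is a non-zero effective class \cite{Ba}. It has $u_i\cdot R=1$ on $C'$ and $u_i\cdot R\le0$ elsewhere. Hence $\beta-R$ is movable, of degree at most one on every $v_a$. Since there is no ruling, $\beta=R$. This proves the first two assertions.

Now let $l=1$ and $|C|=m=n+1$. The functions $\ell_i$, $i\in C$, map the polytope of $\mV$ onto the simplex $\Delta=\{\ell_i\ge0,\ \sum_C\ell_i=2\}$. Dually, $X$ maps to $\PP^1$ with general fibre $\PP^n$. The components of the fibre over $0$ correspond to the lower facets of the polytope. These project to the cells of a lattice subdivision of $\Delta$.

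The lattice points of $\Delta$ are its corners and the midpoints of its edges. As the polytope is simple, each corner lies in exactly one cell. A midpoint is a vertex of the subdivision exactly when the two adjacent corners lie in different cells, and it then lies in those two cells only. So the cells determine a partition of $C$, and the cell of a part $K$ is $\{\sum_K\ell_i\ge1\}$. These sets cover $\Delta$ only if there are at most two parts.

If there is one part, $X$ is a $\PP^n$-bundle near $0$. Suppose that there are two parts $K,K'$, with $|K'|\le|K|$, belonging to the rays $j,j'$. By smoothness, both rays map to the generator of the cocharacter lattice of $\PP^1$. So $\ell_{j'}-\ell_j$ is a positive multiple of $\sum_K\ell_i-1$. Smoothness at a midpoint vertex shows that the multiple is $1$. Thus $b_{j'}=b_j+\sum_Kb_i$. Near $0$, therefore, $X$ is the blow-up of a $\PP^n$-bundle along the subspace $\Lambda=\{x_i=0,\ i\in K\}$ of the central fibre.

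The equation of $N$ is $\sum f_{ik}(t)x_ix_k=0$. Here $f_{ik}(0)=0$ for $i,k\in K'$, and the other values $f_{ik}(0)$ are general. The central fibre of the image of $N$ is thus a general quadric containing $\Lambda$. It is smooth because $2|K'|\le n+1$. Near $0$, the variety $N$ is the blow-up of this image along $\Lambda$. The same argument applies over $\infty$.
\end{proof}

\subsection{An estimate}
Let $Z$ be a smooth projective toric variety of dimension $h$. Let $\xi\ne0$ be a movable class on $Z$, and put $q_i=u_i\cdot\xi$. Choose $i_0$ such that $q=q_{i_0}$ is maximal. Let $\tau$ be the smallest cone containing $-b_{i_0}$, and put $p=\dim\tau$. Let $\beta$ be the movable integral class given by
\[
b_{i_0}+\sum_{j\in\tau}w_jb_j=0 .
\]
Put $s=|\supp\beta\cap\supp\xi|\le p+1$. Let $q'$ be the largest $q_j$ with $j\notin\supp\beta$, or zero if there is no such $j$.

Let $A$ be ample. On the face $F_\tau$ of $P_A$ we have $\ell_{i_0}=A\cdot\beta$. Hence on $F_\tau$
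\begin{equation}\label{eq:B}
\sum_{j\notin\supp\beta}q_j\ell_j=B_A:=A\cdot\xi-(A\cdot\beta)q .
\end{equation}
Each $\ell_j$ in this sum is at least $1$ at some vertex of $F_\tau$. At any given vertex, exactly $h-p$ of them vanish. Therefore
\begin{equation}\label{eq:sum}
q'\le B_A,\qquad \sum_iq_i\le sq+B_A+(h-p)q'.
\end{equation}

\begin{lemma}\label{lem:est}
Let $A_1,\dots,A_l$ be ample on $Z$, and put $\sigma=\sum_aA_a\cdot\beta$. Let $e=A\cdot\beta$ for some ample $A$ with $A\cdot\xi\le1$. Then
\begin{align}
\Big(c_1(Z)-\sum_aA_a\Big)\cdot\xi&\le(s-\sigma)q+(h-l+1-p)q'\label{eq:est1}\\
&\le\max\Big\{0,\ \frac{s-\sigma}{e},\ \frac{h-l+1+s-p-\sigma}{e+1}\Big\}.\label{eq:est2}
\end{align}
\end{lemma}

\begin{proof}
We have $\sum_aA_a\cdot\xi\ge\sigma q+B_{A_1}+(l-1)q'$. Subtracting this from \eqref{eq:sum} for $A_1$ gives \eqref{eq:est1}. We also have $0\le q'\le q$ and $eq+q'\le1$. So $(q,q')$ lies in the triangle with vertices $(0,0)$, $(\frac1e,0)$ and $(\frac1{e+1},\frac1{e+1})$. Evaluating at these vertices gives \eqref{eq:est2}.
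\end{proof}

\subsection{The case of small rulings}

\begin{proposition}\label{prop:min}
Under the assumptions of Theorem \ref{thm:class}, suppose that every ruling has size at most $l$. Then $N$ is of type {\rm(a)}, {\rm(b)} or {\rm(c)}. If moreover $l\ge3$ and a ruling exists, then the ruling is unique and has size two. In that case $X=\PP^1\times\PP^{m-1}$ and $\mV=\mO(1,2)\oplus\mO(1,1)^{\oplus(l-1)}$.
\end{proposition}

\begin{proof}
Let $\xi$ be a vertex of $\Xi$ with $c_1(N)\cdot\xi=\mu(N)>n/2-1$.

\smallskip\noindent{\bf Case 1: there is a ruling.}
Then $l\ge2$. Let $C_1,\dots,C_k$ be the supports of all the rulings, and put $r=\sum(|C_t|-1)$. Repeated use of Lemma \ref{lem:one} gives a tower of projective bundles $X\to Z$ with $\dim Z=m-r$. It has a toric section for each $S\in C_1\times\dots\times C_k$. Let $A_{a,S}$ be the ample class on $Z$ obtained by restricting $v_a$ to this section. If $\eta$ is a class on $X$ with image $\bar\eta$ on $Z$, then \eqref{eq:ell} gives
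\begin{equation}\label{eq:sec}
A_{a,S}\cdot\bar\eta=v_a\cdot\eta-\sum_{i\in S}u_i\cdot\eta .
\end{equation}

Call $(S_1,\dots,S_l)$ \emph{admissible} if every element of every $C_t$ occurs in some $S_a$. Since $|C_t|\le l$, there is an admissible choice with any one $S_a$ prescribed. For an admissible choice put $A_a=A_{a,S_a}$. By \eqref{eq:sec},
\[
\mu(N)\le\Big(c_1(Z)-\sum_aA_a\Big)\cdot\bar\xi,\qquad A_{a,S}\cdot\bar\xi\le1 .
\]
In particular $\bar\xi\ne0$. Apply Lemma \ref{lem:est} to $\bar\xi$, with $e=\max_{a,S}A_{a,S}\cdot\beta$.

We claim that $e\ge2$. Lift $\beta$ to $X$ and add multiples of the rulings, so that the minimum of its degrees on $u_i$, $i\in C_t$, is zero for each $t$. If $e=1$, then \eqref{eq:sec} shows that all these degrees vanish and that the lift is a further ruling. This is impossible.

Take any admissible choice in which some $A_a\cdot\beta$ equals $e$. Then $\sigma\ge l-1+e\ge3$. The last term of \eqref{eq:est2} is at most
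\[
\frac{n+2-r-\sigma}{e+1}\le\frac{n-2}3\le\frac n2-1 .
\]
Hence $(p+1-\sigma)/e>n/2-1$, and so $p+1-\sigma\ge n-1$. As $p\le n+l-r$, this forces
\[
r=1,\qquad e=2,\qquad\sigma=l+1,\qquad p=\dim Z .
\]
Some $A_a\cdot\beta$ equals $1$, so $Z=\PP^{m-1}$ by Lemma \ref{lem:one}. Thus $X=\PP(\mO\oplus\mO(c))$ for some $c\ge0$. The degrees of each $v_a$ on the two sections differ by $c$, and they lie in $\{1,2\}$.

If $c=0$, we obtain the pair in the statement, and $N$ is a quadric fibration. Indeed, the general linear equations have constant rank over $\PP^1$. If $c=1$, there is an admissible choice with $\sigma=2l-1$, so $l=2$. Then $N$ is a smooth intersection of two quadrics blown up at a point.

\smallskip
From now on there is no ruling. Apply Lemma \ref{lem:est} with $Z=X$, $A_a=v_a$ and $e=\max_av_a\cdot\beta$. Then $e\ge2$ and $\sigma\ge l-1+e$.

\smallskip\noindent{\bf Case 2: $(s-\sigma)/e>n/2-1$.}
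Since $s-\sigma\le n+2-e$, we have $e<2+4/n$.

Suppose that $e=3$. Then $n=3$, $p=m$ and $\sigma=l+2$. If $l\ge2$, Lemma \ref{lem:one} gives $X=\PP^m$, and $N$ is a cubic threefold. If $l=1$, then $\tau$ is a maximal cone and $\sum_\tau\ell_j\le3$ on the polytope. So in the affine chart of $\tau$, the equation of $N$ has degree at most three. In both cases $N$ is of type (a).

Suppose that $e=2$. Then $p+1-\sigma\ge n-1$, that is, $(m-p)+(\sigma-l)\le2$. If $p=m$, Lemma \ref{lem:two} gives $X=\PP^m$, and $N$ is of type (b). Otherwise $p=m-1$ and $\sigma=l+1$. For $l=1$, Lemma \ref{lem:two} shows that $N$ is of type (c). For $l\ge2$, Lemma \ref{lem:one} shows that $X$ is a projective bundle over $\PP^1$, and $N$ is a quadric fibration.

\smallskip\noindent{\bf Case 3: $(s-\sigma)/e\le n/2-1$.}
Put $\delta=p+1-s\ge0$. By \eqref{eq:est2},
\[
\frac{n+2-\delta-\sigma}{e+1}>\frac n2-1 .
\]
For $e\ge3$ the left-hand side is at most $(n-1)/4$, which is impossible. So $e=2$ and $\delta+\sigma<5-n/2$. In particular $\delta+\sigma\le3$.

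We first exclude $\delta=0$, which means $\supp\beta\subset\supp\xi$. Suppose that $v_a\cdot\xi=1$ for exactly one $a$. Then $\xi\pm\epsilon(\beta-(v_a\cdot\beta)\xi)\in\Xi$ for small $\epsilon$. As $\xi$ is a vertex, it is proportional to $\beta$. So $q'=0$, and \eqref{eq:est1} contradicts the assumption of Case 3. The other possibility is $l=2$, $\sigma=3$, $n=3$ and $v_1\cdot\xi=v_2\cdot\xi=1$. Then $p\le3$, and \eqref{eq:sum} for the bundle of degree two on $\beta$ gives
\[
\mu(N)=\sum q_i-2\le(p-1)q+(5-p)q'-1\le\tfrac13 .
\]
This is again a contradiction.

Hence $\delta=1$, $\sigma=2$, $l=1$, $n=3$ and $s=p\le3$. Lemma \ref{lem:two} applies to $C=\supp\beta$, and it settles the case $p=3$. Let $p\le2$. We show that $N$ is of type (a).

By \eqref{eq:est1} we have $(p-2)q+(4-p)q'>1/2$, so $q\ge q'>1/4$. The number $B=1-2q$ of \eqref{eq:B} is at least $q'$. Therefore
\[
q<\tfrac38,\qquad \tfrac14<B<\tfrac12 .
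\]
Since $\xi$ is a vertex and $l=1$, we have $|\supp\xi|\le m+1=5$. Equality holds, because $\sum q_i>3/2$. So $J=\supp\xi\setminus C$ has $5-p=\dim F_\tau+1\ge3$ elements. For distinct $j,j'\in J$ we have
\[
q_j+q_{j'}>\tfrac32-(2q+B)=\tfrac12>B .
\]
By \eqref{eq:B}, exactly one $\ell_j$ with $j\in J$ is non-zero at each lattice point of $F_\tau$. At a vertex of $F_\tau$, the rays of the other elements of $J$ therefore complete $\tau$ to a basis of the lattice. Looking at the lattice points next to the vertices, we find $q_j=B$ for all $j\in J$.

It follows that $\sum_C(q_i/B)b_i=-\sum_Jb_j$ is a lattice vector. The $p$ rays in $C\cap\supp\xi$ span a cone, so they are part of a basis. Hence the numbers $q_i/B$ are integers. Since $q<2B$, all five non-zero $q_i$ equal $B=1/3$. Thus the five rays of $\supp\xi$ generate the lattice and have sum zero, and their functions $\ell_i$ have sum $3$. The Newton polytope lies in that of a cubic in $\PP^4$, as required.
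\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}\label{subsec:swap}
By Proposition \ref{prop:min}, we may assume that the largest ruling has size $p+1>l$. Put $c=p+1-l$. We use the Cayley trick to exchange the fibre co-ordinates with the equations.

Write $X=\PP(\mE)\to X'$ with $\mE=\bigoplus_{i=0}^p\mE_i$, and $\mV_a=\mO(1)\otimes\mG_a$. The section defining $N$ is a general map $\varphi\colon\mE\to\mG=\bigoplus\mG_a$. Its entries are sections of the ample bundles $\mG_a\otimes\mE_i^\vee$. The transpose of $\varphi$ defines
\[
N'\subset X^\vee:=\PP(\mG^\vee).
\]
This is a general complete intersection for the $p+1$ ample bundles $\mO(1)\otimes\mE_i^\vee$. It has dimension $n'=n-2c$, and is empty if $n'<0$.

Let $\xi\in\Xi$ attain $\mu(N)$. Let $\xi^\vee$ be the class on $X^\vee$ with the same image in $X'$ and with $\mO(1)\cdot\xi^\vee=1-\mO(1)\cdot\xi$. For $l=1$ this is consistent, because then $v_1\cdot\xi=1$. The degrees of $\xi^\vee$ on the fibre co-ordinates are $1-v_a\cdot\xi\ge0$. Its degrees on the equations are $1-u_i\cdot\xi\le1$. Therefore
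\begin{equation}\label{eq:swap}
\mu(N')\ge c_1(N')\cdot\xi^\vee=\mu(N)-c>n'/2-1 .
\end{equation}

Suppose that $n'=2$. By \eqref{eq:swap}, the class $-c_1(N')$ is not effective on $X^\vee$. The Koszul complex, Kodaira vanishing and $H^2(X^\vee,\mO)=0$ show that every section of $K_{N'}$ extends to $X^\vee$. So $p_g(N')=0$.

Suppose that $n'\ge3$. A ruling of $X^\vee$ other than the fibre class is supported on rays of $X'$. Its image has degree one on every $\mG_a\otimes\mE_i^\vee$. As in Case 1 above, it lifts to a ruling of $X$ of the same size. So all rulings of $X^\vee$ have size at most $p+1$. By Proposition \ref{prop:min}, $N'$ is of type (a), (b) or (c).

The locus where $\varphi$ has corank at least two is empty if $l=1$. Otherwise it is empty or has codimension $2(c+2)$ in $X'$. As $\dim X'=n'+c+1$, it is also empty if $n'\le3$. In these cases $N'$ maps isomorphically onto the degeneracy scheme, and $N$ is of type (d).

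There remains the case $l\ge2$, $n'\ge4$. The last part of Proposition \ref{prop:min} applies to $X^\vee$. It shows that $l=2$, that $X'$ is a projective space, and that $\varphi$ has one quadratic column and $p$ linear columns. So $X$ is the blow-up of $\PP^{n+2}$ along a subspace $\Lambda\cong\PP^c$. The variety $N$ is the proper transform of a general intersection of two quadrics containing $\Lambda$. This intersection is smooth, since $2c\le n$. Indeed, its Jacobian along $\Lambda$ is a general $2\times(n+2-c)$ matrix of linear forms, which drops rank in codimension $n+1-c>c$. So $N$ is of type (b). \qed

\subsection{Reduction to low dimension}
Consider the smallest class of smooth projective varieties with the following two properties. It contains toric varieties, cubic threefolds, curves and surfaces with $p_g=0$. It is closed under deformation, disjoint union, projective bundles, and blow-ups and blow-downs with centres in the class. We call its members \emph{elementary}.

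An elementary variety is reconstructible, by Theorem \ref{thm:blow} and Lemma \ref{lem:low}. It also satisfies
\begin{equation}\label{eq:hodge}
h^{p,q}=0\qquad\text{for }|p-q|\ge2,
\end{equation}
since all the operations preserve this property.

\begin{proposition}\label{prop:elem}
The varieties listed in Theorem \ref{thm:class} are elementary.
\end{proposition}

\begin{proof}
\emph{Scrolls with elementary centre.}
Near $N'$, row and column operations reduce $\varphi$ to an identity block and a row $(x_0,\dots,x_c)$. The $x_i$ are local equations of $N'$, and the scroll is $\{\sum x_iy_i=0\}\subset X'\times\PP^c$. On $\Bl_{N'}X'$ we can divide the row by the equation of the exceptional divisor. So the kernel of $\varphi$ extends to a subbundle $\mathcal K$ of rank $c$. The same local equations show that
\[
\PP(\mathcal K)\cong\Bl_\Gamma N,
\]
where $\Gamma\subset N$ is the $\PP^c$-bundle over $N'$. Hence $N$ is elementary.

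\emph{Type} (a).
An irreducible cubic in $\PP^4$ is smooth, rational, or a cone over a smooth plane cubic. So $N$ is birational to an elementary threefold. Weak factorization \cite{AKMW} connects the two by blow-ups and blow-downs along points and smooth curves.

\emph{Type} (c).
We use hyperbolic reduction, as in \cite{KS}. Let $N\subset\PP(\mE)$ be a smooth quadric or a quadric fibration. If $\rank\mE\le2$, then $\dim N\le1$. Otherwise $N$ has a section $\Gamma=\PP(\mathcal L)$, by Tsen's theorem. Since $N$ is smooth, $\Gamma$ meets each fibre at a smooth point. Locally on the base the equation is therefore $x_0x_1+g(x_2,\dots)=0$, with $\Gamma=[1:0:\dots:0]$. The form $g$ defines a smooth quadric or quadric fibration $N'\subset\PP(\mathcal L^\perp/\mathcal L)$. Projection from $\Gamma$ gives
\[
\Bl_\Gamma N\cong\Bl_{N'}\PP(\mE/\mathcal L).
\]
By induction on the rank, $N$ is elementary. So are its blow-ups along linear subspaces.

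\emph{Type} (b).
Quadrics have just been treated. Deform an intersection of two quadrics to a general one containing $\Lambda\cong\PP^c$, where $c=\lfloor n/2\rfloor$. By Section \ref{subsec:swap} it is smooth. Its blow-up along $\Lambda$ is a scroll whose centre has dimension $n-2c\le1$. Hence it is elementary, and so are its blow-ups along linear subspaces.
\end{proof}

\section{The Proof of the Reconstruction}

\subsection{Main Theorem}
Let $\mV$ be a sum of ample line bundles and let $N$ be the zero locus of a transverse section. Varieties of dimension at most two are covered by Lemma \ref{lem:low}, so we take $n=\dim N\ge3$. The Lefschetz theorems give $H_2(N)\cong H_2(X)$ and an orthogonal decomposition
\[
H^*(N)=\Ha\oplus\Hv .
\]
Here $\Ha$ is the image of $H^*(X)$, and $\Hv\subset H^n(N)$ is the kernel of the push-forward to $X$. Ambient classes of positive degree annihilate $\Hv$. So the group $G$ of isometries of $\Hv$, which is orthogonal or symplectic, acts on $H^*(N)$ by ring automorphisms.

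\begin{theorem}[Main theorem]\label{thm:main}
Let $X$ be any smooth projective toric variety and let $\mV$ be any sum of ample line bundles on $X$. Let $N$ be the zero locus of a transverse section, of dimension $n\ge3$. Then equivariant Floer cohomology reconstructs the big QDM of $N$ over the whole of $H^*(N)$, in the sense of Definition \ref{def:rec}. More precisely:
\begin{enumerate}
\item Suppose that Condition \ref{cond} holds. Then Proposition \ref{prop:rel} and Lemma \ref{lem:dim} compute all invariants of $N$ from the pairing on $\Hv$ and the modules
\[
FH^*_{T^2}(L_{X/\mV}),\qquad FH^*_{T^2}(L_{X/(\mV/\mV_a)}),\qquad FH^*_{T^2}(L_{D_i/\mV}),
\]
where $1\le a\le l$ and $i\in I$. The invariants are preserved by $G$.
\item Suppose that Condition \ref{cond} fails. Then $N$ is a deformation of a variety in Theorem \ref{thm:class}. Theorems \ref{thm:blow} and \ref{thm:hu} compute its invariants from classical data and the Floer cohomologies of toric varieties and of $(\PP^4,\mO(3))$.
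\end{enumerate}
Case {\rm(1)} occurs whenever $h^{p,q}(N)\neq0$ for some $|p-q|\ge2$.
\end{theorem}

By deformation invariance, we may assume in the proof that the section is general.

\subsubsection{When Condition \ref{cond} holds}
Let $Y_a\supset N$ be the complete intersection obtained by omitting the $a$-th equation. Put $Z_i=N\cap D_i$. These varieties are smooth. We need two facts.
\begin{itemize}
\item The push-forward $H^*(N)\to H^*(Y_a)$ kills $\Hv$. This holds because $H^{n+2}(Y_a)$ injects into $H^*(X)$ under push-forward.
\item The restriction $H^*(N)\to H^*(Z_i)$ kills $\Hv$. This holds because $H^n(Z_i)$ injects into $H^*(D_i)$ under push-forward, and push-forward commutes with the transverse restriction to $D_i$.
\end{itemize}
Both maps are therefore $G$-invariant, and their images consist of ambient classes.

We use induction on the degree of $d$ with respect to an ample class. Invariants of degree zero are classical. Consider an invariant of degree $d\ne0$, with $k$ insertions in $\Hv$ and the others in $\Ha$. If $k=0$, it is given by Theorem \ref{thm:amb}. Otherwise one of three cases occurs.

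\emph{Suppose that $k\le v_a\cdot d+1$ for some $a$.}
Apply Proposition \ref{prop:rel}(i) to $N\subset Y_a$. In each tree, split the diagonal of $N$ where the edges meet the vertices on $N$. These vertices give local invariants of $N$ of smaller degree. They are known by Theorem \ref{thm:qrr} and induction. Every class inserted at a vertex on $Y_a$ is ambient or is pushed forward from $N$, so it is ambient. By Theorem \ref{thm:amb}, these vertices are computed from $FH^*_{T^2}(L_{X/(\mV/\mV_a)})$.

\emph{Suppose that $u_i\cdot d<0$ for some $i$.}
Apply Proposition \ref{prop:rel}(ii) to $Z_i\subset N$, and split the diagonal of $N$ in the same way. The vertices on $N$ have smaller degree. Every class inserted at a vertex on $Z_i$ is restricted from $N$, so it is ambient. These vertices are computed from $FH^*_{T^2}(L_{D_i/\mV})$.

\emph{Suppose that neither holds.}
Then $k>2$ and $d/(k-2)\in\Xi$. Condition \ref{cond} gives $c_1(N)\cdot d\le(k-2)(n/2-1)$. The invariant vanishes by Lemma \ref{lem:dim}.

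This completes the induction. The space $\Hv$ has entered only through the ring $H^*(N)$, its pairing and the two maps above. So every step commutes with $G$. This proves (1).

\subsubsection{When Condition \ref{cond} fails}
By Theorem \ref{thm:class} and Proposition \ref{prop:elem}, $N$ is elementary. This proves (2). The last assertion of the theorem follows from \eqref{eq:hodge}. \qed

\begin{remark*}
Suppose that $n$ is even and that the monodromy on $\Hv$ is infinite. Then case (1) occurs. Otherwise $\Hv$ would be of type $(n/2,n/2)$, and the monodromy would preserve a definite lattice.
\end{remark*}

\subsection{Hypersurfaces which are not ample}
Now let $\mV$ be a single nef line bundle. Its Newton polytope may be singular and need not have full dimension. The zero locus $N$ can have non-ambient classes in many degrees.

\begin{theorem}\label{thm:nef}
Suppose that every face of dimension at least four of the Newton polytope $P$ of $\mV$, including $P$ itself, either is a smooth polytope or has a lattice point in its relative interior. Then the zero locus $N$ of a general section of $\mV$ is reconstructible.
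\end{theorem}

\begin{proof}
We use induction on $\dim X$. The polytope of $\mV$ on an orbit closure is a face of $P$. So the intersections of $N$ with proper orbit closures are reconstructible.

Let $X_P$ be the toric variety of $P$. Let $X_0$ be a projective toric resolution of it, with $X_0=X_P$ if $P$ is smooth. Then $X$ is equivariantly birational over $X_P$ to the product of $X_0$ and a projective space. By equivariant weak factorization \cite{AKMW}, the two are connected by blow-ups and blow-downs along orbit closures. The intermediate varieties are smooth projective toric varieties over $X_P$. The zero loci are transverse to the centres, so they undergo the corresponding blow-ups and blow-downs. By Theorem \ref{thm:blow}, we may assume that $X=X_0$.

If $n=\dim N\le2$ or $P$ is smooth, we are done by Lemma \ref{lem:low} or Theorem \ref{thm:main}. Otherwise $n\ge3$ and $P$ has an interior lattice point. This point expresses $K_N=v_1-\sum u_i$ as a non-negative combination of the $u_i$.

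Put $Z_i=N\cap D_i$. Blow up $X$ successively along the $Z_i$, each regarded as a divisor in the proper transform of $N$. The resulting variety $Y$ is reconstructible. It contains a copy of $N$, with normal class $\rho=v_1-\sum u_i=K_N$. The $i$-th exceptional divisor meets $N$ transversally along $Z_i$. So every class pushed forward from $Z_i$ to $N$ is restricted from $Y$.

Let $N^\circ$ be the intersection of $N$ with the open torus. By mixed Hodge theory, the quotient of $H^j(N)$ by these push-forwards is $W_jH^j(N^\circ)$. This vanishes for $j>n$, since $N^\circ$ is affine. For $0<j<n$, the group $H^j(N^\circ)$ is that of the torus \cite{DK}. It has weight $2j$, so the quotient vanishes again. Hence $H^j(Y)\to H^j(N)$ is onto for $j\ne n$. In particular, curve classes of $N$ are distinguished in $Y$.

We now use induction on the degree of $d$ with respect to an ample class of $Y$. If some $u_i\cdot d$ is negative, apply Proposition \ref{prop:rel}(ii) to $Z_i\subset N$. Otherwise $\rho\cdot d=-c_1(N)\cdot d\ge0$. An invariant with at least two insertions in $H^n(N)$ then vanishes by Lemma \ref{lem:dim}. An invariant with at most one is computed by Proposition \ref{prop:rel}(i), applied to $N\subset Y$.
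\end{proof}

\section{Examples}

\begin{example}
Let $N$ be the blow-up at a point of a hypersurface of degree $D\ge4$ in $\PP^{n+1}$, with $n\ge3$. It is an ample divisor of class $v=DH-E$ in the blow-up of $\PP^{n+1}$. The movable cone is spanned by the classes of a general line and of a line through the point. So $\mu(N)=\max\{0,(n+2-D)/D\}$, and Condition \ref{cond} holds.

A line $\epsilon\subset E$ has $v\cdot\epsilon=1$ and $c_1(N)\cdot\epsilon=n-1$. Thus the inequality of Condition \ref{cond} fails on the Mori cone. Proposition \ref{prop:rel}(i) and Lemma \ref{lem:dim} do not cover all invariants here, and the second relation supplies the rest.
\end{example}

\begin{example}
The $G$-invariance in Theorem \ref{thm:main}(1) can fail in case (2). Let $N\subset\PP^{c+1}\times\PP^c$ have bidegree $(D,1)$, with $c,D\ge2$. It is a scroll of dimension $2c$ whose centre consists of $D^{c+1}$ points. Let $F_j\cong\PP^c$ be the fibres over these points. A class $\gamma=\sum a_j[F_j]$ with $\sum a_j=0$ lies in $\Hv$.

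Let $\epsilon$ be the class of a line in $\PP^c$. Near the lines in $F_j$, the space of lines of class $\epsilon$ in $N$ is the total space of the dual of the universal quotient bundle on $Gr(2,c+1)$. It is smooth of the expected dimension $3(c-1)$. The insertion $[F_j]$ induces $-1$ times the class of the zero section, since the excess bundle has degree $-1$ on each line. The triple self-intersection of the zero section is $1$. Hence
\[
\langle\gamma,\gamma,\gamma\rangle_\epsilon=-\sum_ja_j^3 ,
\]
which is not preserved by $-1\in G$.
\end{example}

\begin{example}
Cubic threefolds occur as centres in every odd dimension greater than three. Take $X=\PP(\mO(-3)\oplus\mO(-1)^{\oplus c})$ over $\PP^{4+c}$. Let $N$ be the ample divisor $\{y_0f+\sum_{i=1}^cy_ix_i=0\}$, where $f$ is a general cubic form and the $x_i$ are independent linear forms. Then $n=3+2c$, and $N$ is a scroll whose centre is a cubic threefold.

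Consider the movable class of degree $1/3$ on the base co-ordinates, $0$ on $y_0$ and $2/3$ on the other $y_i$. It gives $\mu(N)\ge c+2/3=n/2-5/6$. So $N$ falls under case (2). Its big QDM is obtained by blowing up $\PP^{4+c}$ along the cubic threefold, forming a $\PP^{c-1}$-bundle and blowing down once.
\end{example}

\end{document}
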